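\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{{\cal V}}
\newcommand{\Sy}{{\cal S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CPb}{\overline{\C P^2}}
\newcommand{\mn}{\medskip\noindent}
\newcommand{\bn}{\bigskip\noindent}
\newcommand{\pf}{\mn{\bf Proof.} }
\newcommand{\note}{\bn{\bf Note.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\newtheorem{cor}{Corollary}
\newtheorem{teo}{Theorem}
\newtheorem{lema}{Lemma}

\title{Anti-self-dual almost-K\"ahler metrics on \\ blow-ups of symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every compact symplectic four-manifold, once it is blown up at
sufficiently many points, admits an anti-self-dual metric compatible with its
symplectic form. The associated almost-complex structure has least energy among
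the orthogonal ones with the same orientation, so minimizers of this kind occur
with every finitely presented fundamental group. The exceptional spheres can be
given equal areas, with any prescribed sum larger than an explicit curvature
integral. For K\"ahler surfaces whose first Chern class is definite or zero this
bound is optimal.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a compact oriented Riemannian four-manifold, and let $J$ be an
orthogonal almost-complex structure inducing the orientation. Its K\"ahler form
$\omega=g(J\cdot,\cdot)$ is self-dual, and its energy is
$$E(\omega)=\int_M|\nabla\omega|^2\,vol.$$
When $d\omega=0$ the structure is called almost-K\"ahler, and $g$ is said to be
{\em compatible} with the symplectic form $\omega$.

If $g$ is not K\"ahler, it is in general hard to decide whether some $J$ has least
energy. Bor, Hern\'andez-Lamoneda and Salvai [BHS] found a sufficient condition:
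if $g$ is {\em anti-self-dual} (ASD), that is, if the self-dual Weyl curvature
$W^+$ vanishes, then $J$ is a minimizer as soon as it is integrable or
almost-K\"ahler. This leads to the problem of finding the manifolds on which such
structures exist.

The integrable case is very restrictive. By Boyer [B], the surface is either of
class VII or conformal to a scalar-flat K\"ahler surface, and in the latter case
it has Kodaira dimension $-\infty$ or is Ricci-flat. Non-integrable
almost-K\"ahler examples were obtained by deforming scalar-flat K\"ahler metrics
([A], [BHS], [K1]; see also [BL]), and by I. Kim on $K3\#3\CPb$ [K2]. To our
knowledge no example was known with positive Kodaira dimension, or on a manifold
without K\"ahler metrics.

The main result of this paper (Theorem 1) is that {\em every compact symplectic
four-manifold has a symplectic blow-up which admits a compatible ASD metric}.
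This is a symplectic counterpart of the theorem of Taubes [T] that $M\#k\CPb$
carries an ASD metric for every compact oriented $M$ and all large $k$. Moreover,
the areas of the exceptional spheres are prescribed in advance. They are all
equal, and their sum $A$ is any number above a certain curvature integral. An
integral formula forces $A\geq c_1\cdot[\omega]$. For many K\"ahler surfaces,
including $\C P^2$, the strict form of this inequality is also sufficient when
the number of points is large (Theorem 2).

\bn The construction rests on two observations. The first is that a symplectic
blow-up can be performed in {\em any} orthogonal complex structure $I$ making an
acute angle with $J$. The Burns metric of $I$ is then conformal to a compatible
ASD metric, and from far away it acts on the equation $W^+=0$ as a point charge.
The choice $I=J$ produces charges in one direction only, but the tilted choices
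produce, in combination, charges in all directions. The second observation is
that, when the points are dense, the linearized equation can be solved locally.
We cut $M$ into small cells and solve the equation up to its mean value on each
cell. The tilts are then adjusted, by Brouwer's theorem, so that all the mean
values vanish. No information about the cokernel of the linearized operator on
$M$ is needed.

\bigskip

The idea of cancelling $W^+$ with many small copies of $\CPb$ is due to Taubes
[T], and it has a parallel in Donaldson's approximation theorem for instantons
[D]. In the K\"ahler setting, Kim, LeBrun and Pontecorvo [KLP] showed that
sufficiently many blow-ups of a ruled surface carry a scalar-flat metric. The
closest precedent for the tilting is [K2], where the three copies of $\CPb$ are
attached to a hyperk\"ahler metric by the method of Donaldson and Friedman [DF].
Weighted H\"older spaces and logarithmic cut-offs are used here as they are for
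K\"ahler blow-ups in [AP] and [S]. None of these existence theorems is used in
the proof.

\bigskip

Section 2 derives the necessary condition and states the theorem. Section 3
studies the tilted Burns metrics, and Section 4 carries out the gluing. The last
section contains examples.

\section{An integral formula}

All compact manifolds are connected and without boundary, and symplectic
manifolds are oriented by $\omega^2$. Norms are such that a K\"ahler form has
length $\sqrt2$. We identify an orthogonal almost-complex structure $J$ inducing
the orientation with the unit section $\omega/\sqrt2$ of $\Lambda^+$. Thus a
metric is compatible with a symplectic form exactly when the form is self-dual of
length $\sqrt2$.

Let $\V$ be the bundle of trace-free symmetric endomorphisms of $\Lambda^+$, so
that $W^+$ is a section of $\V$. A subscript $0$ on an endomorphism denotes its
trace-free part, and $s$ is the scalar curvature. For a K\"ahler metric,
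\begin{equation}\label{kahler}
W^+=\frac s4\,(J\otimes J)_0 .
\end{equation}

\begin{lema}
On a compact almost-hermitian four-manifold,
$$E(\omega)=\int_M\Big(2|d\omega|^2+4\langle W^+J,J\rangle-\frac23s\Big).$$
If $d\omega=0$, then
\begin{equation}\label{energy}
E(\omega)=6\int_M\langle W^+J,J\rangle-4\pi\,c_1\cdot[\omega].
\end{equation}
\end{lema}

\pf Both formulas are known. The first comes from integrating the Weitzenb\"ock
formula $dd^*+d^*d=\nabla^*\nabla-2W^++s/3$ on $\Lambda^+$ against $\omega$. For
the second, eliminate $\int s$ by Blair's formula
$\int_M(s+\frac12|\nabla\omega|^2)=4\pi c_1\cdot[\omega]$ (see [AD]). \qed

Recall that a symplectic blow-up removes the interior of a Darboux ball of radius
$R$ and collapses the Hopf circles of its boundary. The result is an exceptional
sphere of area $\pi R^2$ (see [MS]). By a {\em $(k,A)$-blow-up} of $(M,\omega)$
we mean a blow-up in $k$ disjoint balls, with exceptional spheres all of area
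$A/k$. It is diffeomorphic to $M\#k\CPb$, and the operation lowers
$c_1\cdot[\omega]$ by $A$. Lemma 1 gives the following; the minimizing property
is the almost-K\"ahler case of [BHS, Theorem 1].

\begin{cor}
Suppose that a $(k,A)$-blow-up of $(M,\omega)$ has a compatible ASD metric. Then
the associated almost-complex structure has least energy among all orthogonal
ones inducing the same orientation, and this energy is
$$4\pi\,(A-c_1(M)\cdot[\omega]).$$
In particular $A\geq c_1(M)\cdot[\omega]$, with equality if and only if the
structure is K\"ahler.
\end{cor}

For $W\in\V$ with lowest eigenvalue $\nu$, put $\mu(W)=|WJ-\nu J|$. For a metric
$g$ compatible with $\omega$, put
$$A(g)=\frac1\pi\int_M\mu(W^+)\,vol .$$

\note For a K\"ahler metric, (\ref{kahler}) gives
$A(g)=\frac1{4\pi}\int_M\max(s,0)$.

\bigskip

Our main result is the following.

\begin{teo}
Let $(M,\omega)$ be a compact symplectic four-manifold, let $g$ be any compatible
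metric, and let $A>A(g)$. Then for every sufficiently large integer $k$ there is
a $(k,A)$-blow-up of $(M,\omega)$ which admits a smooth compatible ASD metric.

The associated almost-complex structure is not integrable. It has least energy
among the orthogonal almost-complex structures inducing the same orientation.
\end{teo}

\bn{\bf Remarks.}
\begin{enumerate}
\item Blowing up cannot be avoided in general, since an ASD manifold has
non-positive signature.
\item By Lemma 1, the minimizers correspond to the harmonic self-dual forms of
length $\sqrt2$. So when $b_+(M)=1$ the minimizer is unique up to sign.
\item The lower bound on $k$ depends on $g$ and $A$. We make no attempt to
estimate it.
\end{enumerate}

\bn{\bf Proof of the second assertion.} The trace of $W^+$ over $J^\perp$ is
$-\langle W^+J,J\rangle$. Hence $\nu\leq-\frac12\langle W^+J,J\rangle$, and
$\mu(W^+)\geq\frac32\langle W^+J,J\rangle$. By (\ref{energy}),
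$A>A(g)\geq c_1\cdot[\omega]$. Now apply Corollary 1. \qed

The existence of the metric is proved in the next two sections.

\section{Tilted Burns metrics}

\subsection{Compatible deformations}

For a trace-free symmetric endomorphism $h$ of the tangent bundle, put
$g_h=g(e^h\cdot,e^h\cdot)$. The form
$$h\cdot\omega=\omega(h\cdot,\cdot)+\omega(\cdot,h\cdot)$$
is anti-self-dual, and it vanishes exactly when $hJ=-Jh$. Let $\Sy$ be the rank 6
bundle of these $h$. If $g$ is compatible with $\omega$, then $h\mapsto g_h$ is a
bijection from the sections of $\Sy$ onto the compatible metrics. We use the
isometry $e^h$ to identify the bundles $\Sy,\V$ of $g_h$ with those of $g$. Then
\begin{equation}\label{F}
F_g(h):=W^+(g_h)=a(h)\,{\rm Rm}_g+b(h)\,\nabla^2h+c(h)(\nabla h,\nabla h),
\end{equation}
where $a,b,c$ are universal smooth functions. Let $D_g$ be the linearization of
$F_g$ at $h=0$.

If $g$ is ASD, then $D_{u^2g}=u^{-2}D_g$ for positive functions $u$. Also
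$D_gh_Y=0$ for every vector field $Y$, where $h_Y$ is the trace-free part of
$\frac12{\cal L}_Yg$.

Let $(g_0,J_0,\omega_0)$ be the standard structure on $\R^4$, let $r=|x|$, and
write $F_0,D_0$ for $F_{g_0},D_{g_0}$. {\em The symbol of $D_0$ restricted to
$\Sy$ is surjective.} To see this, take an orthonormal basis with $J_0e_0=e_1$
and $J_0e_2=e_3$. Up to a non-zero factor, the symbol at $e_0$ sends $h$ to the
trace-free part of the block $(h_{ij})_{1\leq i,j\leq3}$. For $h\in\Sy$ this block
is an arbitrary symmetric matrix with $h_{22}+h_{33}=0$, and these matrices form
a complement to the multiples of the identity.

Taking the Fourier transform of the symbol of $D_0^*(D_0D_0^*)^{-1}$, with $D_0$
restricted to $\Sy$, we get a kernel $G$ with values in ${\rm Hom}(\V,\Sy)$. It is
smooth away from $0$, homogeneous of degree $-2$, and $D_0G=\delta\cdot{\rm id}$.

\bn Given a positive weight function $\rho$, let $C^l_\gamma$ be the H\"older
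space with norm
$$\sup\ \rho^\gamma\Big(\sum_{i\leq l}\rho^i|\nabla^iu|
+\rho^{l+1/2}[\nabla^lu]_{1/2}\Big).$$
The seminorm at a point is taken over the ball of radius a small fixed multiple
of $\rho$. When we write $u=O(\phi)$ for a smooth tensor $u$, the same bound is
understood for each $\rho^i\nabla^iu$. On a Euclidean end, $\rho$ is comparable
to $r$.

We need the following standard fact.

\mn{\it Let $d=1$ or $2$ and $d<\gamma<4$. On $\R^4$, with $\rho=r$ or
$\rho=\sqrt{1+r^2}$, convolution with a kernel which is homogeneous of degree
$d-4$ and smooth away from $0$ is bounded:}
\begin{equation}\label{conv}
C^l_\gamma\longrightarrow C^{l+d}_{\gamma-d}.
\end{equation}

\mn Indeed, the part of the source within distance $\rho(x)/2$ of $x$ is handled
by the Schauder estimate, and the rest by estimating under the integral sign.

We fix a smooth cut-off function $\beta$ with $\beta=1$ on $[0,1]$ and $\beta=0$
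on $[2,\infty)$.

\subsection{The models}

Let $X$ be the symplectic blow-up of $(\R^4,\omega_0)$ with exceptional sphere of
area 1. The complement of this sphere is $\{r>\pi^{-1/2}\}$. The function $r$
extends to $X$, and we take $\rho=r$. Let $H$ be the open hemisphere of unit
vectors $I\in\Lambda^+\R^4$ with $\langle I,J_0\rangle>0$, and put
$$\Phi(I)=\frac{(I\otimes I)_0}{\langle I,J_0\rangle}\in\V .$$

\begin{lema}
There is a smooth family $g_I$, $I\in H$, of compatible ASD metrics on $X$ with
the following property. If we write $g_I=(g_0)_{S_I}$ outside the exceptional
sphere, then
$$S_I=T_I+O(r^{-4})\qquad(r\geq1)$$
locally uniformly in $I$, where $T_I$ is homogeneous of degree $-2$ and
\begin{equation}\label{charge}
D_0T_I=\pi\,\Phi(I)\,\delta
\end{equation}
as distributions on $\R^4$.
\end{lema}

\pf Let $X_I$ be the complex blow-up of $(\R^4,I)$ at the origin. Put
$c=\langle I,J_0\rangle$ and $t=1/(\pi c)$. The Burns metric on $X_I$ has K\"ahler
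form $\kappa=\frac i2\partial\bar\partial(r^2+t\log r^2)$. Explicitly, it is
$$g_B=dr^2+r^2\theta_3^2+(r^2+t)(\theta_1^2+\theta_2^2),$$
where the $\theta_i$ are an orthonormal coframe of the unit sphere, $\theta_3$ is
dual to the Hopf circles of $I$, and $d\theta_3=2\theta_1\wedge\theta_2$. The
substitution $r=\sqrt t\tan\vartheta$ shows that
\begin{equation}\label{FS}
g_{FS}=t\,(r^2+t)^{-2}g_B
\end{equation}
is the Fubini-Study metric on $X_I\cup\{\infty\}=\CPb$. In particular $g_B$ is
ASD.

Write $\omega_0$ as $c$ times the flat K\"ahler form of $I$, plus the real part
$\phi$ of a constant $I$-holomorphic 2-form. On $X_I$ the form $\phi$ is smooth,
closed, self-dual for $g_B$, and pointwise orthogonal to $\kappa$. Since $c>0$,
$$\omega_I=c\,\kappa+\phi=\omega_0+\sigma_I,\qquad
\sigma_I=\frac1\pi\,\theta_1\wedge\theta_2,$$
is a closed self-dual form without zeros. It gives area 1 to the exceptional
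curve. The metric $2^{-1/2}|\omega_I|\,g_B$ is ASD and compatible with
$\omega_I$. We define $g_I$ by transporting it to $X$, as follows.

For $I=J_0$, the map $x\mapsto\sqrt{r^2+1/\pi}\;x/r$ identifies
$(X_{J_0},\omega_{J_0})$ with $X$. For general $I$, choose
$\xi_I\in\mathfrak{so}_4$, smooth in $I$ and zero at $J_0$, such that $\exp\xi_I$
takes $J_0$ to $I$. The map $x\mapsto\exp(\beta(r)\xi_I)\,x$ lifts to a
diffeomorphism $X_{J_0}\to X_I$ which is the identity for $r\geq2$. Pulling back,
we regard the $\omega_I$ as a family of cohomologous symplectic forms on
$X_{J_0}$.

Near infinity $\omega_I=\omega_0+d\alpha_I$, where $\alpha_I=\theta_3/2\pi$ has
coefficients homogeneous of degree $-1$. Since $H^1(S^3)=0$, the forms
$\omega_I-\omega_{J_0}$ have primitives, smooth in $I$, which equal
$\alpha_I-\alpha_{J_0}$ near infinity. Apply Moser's argument along the arc from
$J_0$ to $I$. The Moser vector fields are homogeneous of degree $-1$ up to
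$O(r^{-3})$, so they are complete. We obtain symplectomorphisms
$X\to(X_I,\omega_I)$, smooth in $I$, of the form
$$x\mapsto x+Y(x)+O(r^{-3})$$
with $Y$ homogeneous of degree $-1$.

The expansion of $S_I$ follows, with
$$2T_I=(g_B-g_0)+u\,g_0+{\cal L}_Yg_0$$
for some function $u$ homogeneous of degree $-2$. All three terms are locally
integrable, and the derivatives of $Y$ and of $\log r^2$ which they involve agree
with the distributional ones. The linearization of $W^+$ at $g_0$ annihilates the
last two terms. A K\"ahler variation $\frac i2\partial\bar\partial\varphi$ of the
flat metric changes the scalar curvature by $-\frac14\Delta^2\varphi$, so by
(\ref{kahler}) it changes $W^+$ by $-\frac1{16}\Delta^2\varphi\,(I\otimes I)_0$.
Since $\Delta^2\log r^2=-16\pi^2\delta$, we get
$D_0T_I=\pi^2t\,(I\otimes I)_0\,\delta$, which is (\ref{charge}). \qed

\begin{lema}
The operator $D_{g_I}:C^6_{3/2}(X,\Sy)\to C^4_{7/2}(X,\V)$ has a bounded right
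inverse. The bound is uniform for $I$ in a compact subset of $H$.
\end{lema}

\pf Having a bounded right inverse is an open condition, so it is enough to treat
one $I$. We work on $X_I$. Each of the three steps below is given by bounded
linear operations.

\mn{\it Reduction to compact support.} Let $P$ be either $D_{g_I}$ or the operator
$d^-:C^7_{1/2}(\Lambda^1)\to C^6_{3/2}(\Lambda^-)$. Near infinity $P$ approaches a
constant coefficient operator $P_0$ with surjective symbol, and $P_0$ has a right
inverse by (\ref{conv}). For large $R$ the same holds for
$P_0+(1-\beta(r/R))(P-P_0)$. Cutting off the resulting solution, we see that every
element of the target of $P$ is the sum of an element of the image and a section
supported in a fixed compact set.

\mn{\it A solution which need not lie in $\Sy$.} Let $f\in C^4_{7/2}$ have compact
support. For a compact ASD Einstein metric of positive scalar curvature, such as
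$g_{FS}$, the adjoint of $D$ (acting on all trace-free tensors) has no kernel
[I]; see also [DF]. So the elliptic operator $DD^*$ is invertible on $\CPb$. By
(\ref{FS}) and conformal covariance, there is a trace-free $h$ of class
$C^{6,1/2}$ on $\CPb$ with $D_{g_I}h=f$.

At a given point, every 1-jet of a symmetric tensor is the 1-jet of a Lie
derivative of the metric. After subtracting a suitable $h_Y$ we may therefore
assume that $h$ and its first derivatives vanish at $\infty$. The
$g_{FS}$-distance to $\infty$ is comparable to $1/r$, so $h\in C^6_2\subset
C^6_{3/2}$.

\mn{\it Correction by a vector field.} In the identity
${\cal L}_Y\omega_I=\nabla_Y\omega_I+(\nabla Y)\cdot\omega_I$, only the trace-free
symmetric part of $\nabla Y$ contributes an anti-self-dual form. Thus
\begin{equation}\label{gauge}
h_Y\cdot\omega_I=({\cal L}_Y\omega_I)^-=d^-(\iota_Y\omega_I).
\end{equation}
The harmonic anti-self-dual forms on $\CPb$ are the multiples of
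$$\omega_{FS}=t\,(r^2+t)^{-2}\big((r^2+t)\,\theta_1\wedge\theta_2
-r\,dr\wedge\theta_3\big),$$
which is $O(r^{-4})$ with respect to $g_I$. Put
$\ell(\psi)=\int\psi\wedge\omega_{FS}$ for $\psi\in C^6_{3/2}(\Lambda^-)$.

We claim that $d^-(C^7_{1/2})=\ker\ell$. The inclusion $\subset$ is Stokes'
theorem. For the other one, the first step lets us assume that $\psi\in\ker\ell$
has compact support. Hodge theory on $\CPb$ then gives $\psi=d^-\alpha$ with
$\alpha$ of class $C^{7,1/2}$ on $\CPb$, and such a form lies in $C^7_2(X_I)$.

Finally, let $Z=r\partial_r$, which is a smooth vector field on $X_I$. We have
$h_Z=O(r^{-2})$ and ${\cal L}_Z\omega_I=2\omega_I-2\sigma_I$. Hence
$$\ell(h_Z\cdot\omega_I)=-2\int\sigma_I\wedge\omega_{FS}\neq0,$$
because the integrand has a fixed sign. Subtracting a multiple of $h_Z$ from $h$
we arrange that $\ell(h\cdot\omega_I)=0$. Then
$h\cdot\omega_I=d^-(\iota_Y\omega_I)$ for some $Y\in C^7_{1/2}$. By (\ref{gauge}),
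$h-h_Y$ lies in $C^6_{3/2}(X,\Sy)$, and $D_{g_I}(h-h_Y)=f$. \qed

\subsection{Averages of charges}

The next lemma explains the function $\mu$ in Theorem 1.

\begin{lema}
Let $\Omega\subset\V$ be a compact set on which $\mu<1$. There are a compact set
$H_0\subset H$ and a constant $C$ with the following property. For each $N\geq1$
there are continuous maps $I_1,\ldots,I_N:\Omega\to H_0$ such that
$$\Big|\frac1N\sum_{a=1}^N\Phi(I_a(W))-W\Big|\leq\frac CN
\qquad\mbox{for all }W\in\Omega.$$
\end{lema}

\pf Let $\cal C$ be the convex hull of $\Phi(H)$. It contains $0$ in its interior.
Otherwise some non-zero trace-free $B$ would satisfy $\langle BI,I\rangle\geq0$ on
$H$, and hence on the whole sphere, which is impossible. So the Minkowski
functional $q$ of $\cal C$ is finite, sublinear and continuous. By the definition
of $\Phi$,
$$q((v\otimes v)_0)\leq|v|\,\langle v,J_0\rangle$$
if $\langle v,J_0\rangle>0$, and by continuity also if $\langle v,J_0\rangle=0$.

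Let $W\in\V$ have lowest eigenvalue $\nu$. By the Cholesky decomposition,
$W-\nu=\sum_{i=1}^3v_i\otimes v_i$ with $\langle v_1,J_0\rangle\geq0$ and
$v_2,v_3\perp J_0$. Therefore
$$q(W)\leq|v_1|\,\langle v_1,J_0\rangle=|(W-\nu)J_0|=\mu(W),$$
and $\Omega$ lies in the interior of $\cal C$.

Cover $\Omega$ by the interiors of finitely many simplices with vertices in
$\cal C$. Barycentric coordinates and a partition of unity give points
$I^1,\ldots,I^L\in H$ and continuous functions $p_l\geq0$ on $\Omega$ with
$$\sum p_l=1,\qquad W=\sum p_l(W)\,\Phi(I^l).$$
Choose a path $\gamma:[1,L]\to H$ with $\gamma(l)=I^l$, and let $H_0$ be its
image. With $\psi(x)=\min(1,\max(0,x))$, put
$$I_a=\gamma\Big(1+\sum_{l=1}^{L-1}\psi\big(a-N(p_1+\cdots+p_l)\big)\Big).$$
Then $I_a=I^l$ whenever $N(p_1+\cdots+p_{l-1})+1\leq a\leq N(p_1+\cdots+p_l)$.
The number of these $a$ differs from $Np_l$ by at most 2, and the estimate
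follows. \qed

\section{Proof of Theorem 1}

Since $A>A(g)$, there is a continuous function $m>\mu(W^+_g)$ on $M$ with
$\int_Mm=\pi A$. The values of $W_g^+/m$, read in all unitary frames, form a
compact subset of $\V$ on which $\mu<1$. Fix $\tau>0$ such that $\mu<1$ on its
closed $\tau$-neighborhood $\Omega$, and apply Lemma 4 to $\Omega$.

There are three parameters, chosen in this order: a large number $n$, a small
number $\eta$, and the number $k$ of points. We put
$$\eps=(n/k)^{1/4},\qquad\lambda^2=A\eps^2/n,$$
and work with $g^\eps=\eps^{-2}g$ and $\eps^{-2}\omega$. At this scale the
exceptional spheres must have area $\lambda^2$. Constants may depend on $n$, but
not on $\eps$, and they depend on $\eta$ only when this is indicated. The symbol
$o(1)$ refers to $\eps\to0$ with $n$ and $\eta$ fixed, and it is uniform in all
other variables.

\subsection{Cells}

Let $\{x_j\}$ be a maximal 1-separated subset of $(M,g^\eps)$. Choose a partition
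of unity $\chi_j$, with uniformly bounded derivatives, such that $\chi_j$ is
supported in $B(x_j,2)$ and equals 1 on $B(x_j,1/4)$. The volumes
$v_j=\int\chi_j$ are bounded above and away from zero.

By compactness of $M$, each $x_j$ is the center of a Darboux chart, of radius
comparable to $1/\eps$, in which $g^\eps=(g_0)_{S_j}$ with
\begin{equation}\label{chart}
S_j(0)=0,\qquad|\partial^iS_j|\leq C_i\,\eps^i\quad(i\geq1).
\end{equation}
This chart also trivializes $\Sy$ and $\V$.

The numbers $\frac n{\pi A}\int\chi_jm$, computed with $g^\eps$, add up to $k$.
Round each of them up or down to an integer $n_j$ in such a way that
$\sum n_j=k$. For $n$ large, $n_j$ is comparable to $n$, and
\begin{equation}\label{count}
\pi\lambda^2n_j=\eps^2v_j\,\big(m(x_j)+O(1/n)+o(1)\big),
\end{equation}
with implied constants independent of $n$.

In $B(x_j,1/8)$ choose $n_j$ points at mutual distances at least $10r_0$, where
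$r_0<1/100$ depends only on $n$. At each such point $p$ we use the Darboux chart
obtained from that of $x_j$ by the affine map $x\mapsto e^{S_j(p)}(x-p)$. Its
linear part is within $O(\eps)$ of the identity. In this chart
$g^\eps=(g_0)_{S_p}$, with $S_p$ satisfying (\ref{chart}). Let $r_p$ be the radial
coordinate.

Let $\hat M$ be the blow-up in the $k$ balls $\{r_p\leq\lambda/\sqrt\pi\}$. After
scaling back it is a $(k,A)$-blow-up of $(M,\omega)$. We take $\rho=r_p$ where
$r_p\leq r_0$, and $\rho=r_0$ elsewhere. On $\hat M$ we have $\rho\geq\eps/C$.

\subsection{Approximate solutions}

Let $\cal B$ be the set of families $y=(y_j)$ with $y_j\in\V$ and
$|y_j|\leq\tau$. For $y\in\cal B$, assign to the $n_j$ points $p$ of the $j$-th
cell the $n_j$ tilts $I_p\in H_0$ which Lemma 4 associates with
$W^+_g(x_j)/m(x_j)+y_j$.

Define a compatible metric $g_y$ on $\hat M$ as follows. It equals $g^\eps$ where
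all $r_p\geq2r_0$. In the chart at $p$ it is $(g_0)_{U+V}$, where
$$U=\beta(r/r_0)\,S_{I_p}(x/\lambda),\qquad V=(1-\beta(r/\lambda))\,S_p(x).$$
For $r\leq\lambda$ this is the rescaled model $\lambda^2g_{I_p}$, so $g_y$ is
smooth on $\hat M$. For $\lambda\leq r\leq3r_0$,
\begin{equation}\label{UV}
U=O(\eps^2r^{-2}),\qquad V=O(\eps r).
\end{equation}

The metrics $g_y$ depend continuously on $y$ in the $C^\infty$ topology. At the
scale $\rho$ they have uniformly bounded geometry and are uniformly comparable,
with all derivatives. We identify their bundles with those for $y=0$, and use the
norms
$$\|h\|=\|h\|_{C^6_{3/2}}\ \mbox{ on sections of }\Sy,\qquad
\|f\|=\|f\|_{C^4_{7/2}}\ \mbox{ on sections of }\V.$$

We split a section $f$ of $\V$ on $\hat M$ as
$$f=f'+\sum_pf_p,\qquad f_p=\beta(r_p/\sqrt\eps)\,f .$$
We regard $f_p$ as a section over $(X,\lambda^2g_{I_p})$, and $f'$ as a section
over $(M,g^\eps)$. The {\em cell averages} of $f$ are
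$$\langle f\rangle_j=\frac1{v_j}\int\chi_jf'\,dx\in\V,$$
computed in the chart at $x_j$. As $r^{-7/2}$ is integrable near $0\in\R^4$,
\begin{equation}\label{avg}
|\langle f\rangle_j|\leq C\|f\|.
\end{equation}

\begin{lema}
If $n$ is large enough, then for all small $\eps$ and all $y\in\cal B$ the tensor
$W_y=W^+(g_y)$ satisfies
$$\|W_y\|\leq C_0\,\eps^2,\qquad
\Big|\frac{\langle W_y\rangle_j}{\eps^2m(x_j)}+y_j\Big|\leq\frac\tau2
\quad\mbox{for all }j.$$
\end{lema}

\pf Where all $r_p\geq2r_0$ we have $W_y=\eps^2W^+_g$, and where some
$r_p\leq\lambda$ we have $W_y=0$. Consider the remaining region
$\lambda\leq r\leq2r_0$ in the chart at $p$. By (\ref{F}) and (\ref{UV}),
$$F_0(U+V)=F_0(U)+F_0(V)+O(\eps^3r^{-3}).$$

For $r\geq2\lambda$ we have $F_0(V)=\eps^2W^+_g$. For $r\leq2\lambda$ both sides
are $O(1)$, which is $O(\eps^3r^{-3})$ there. For $r\leq r_0$ both $F_0(U)$ and
$D_0T_{I_p}$ vanish. For $r\geq r_0$, Lemma 2 gives
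$U=\lambda^2\beta(r/r_0)T_{I_p}+O(\eps^4)$. Altogether,
\begin{equation}\label{error}
W_y=\eps^2W^+_g+\lambda^2D_0\big(\beta(r/r_0)T_{I_p}\big)+O(\eps^3r^{-3}),
\end{equation}
where the middle term is supported in $r_0\leq r\leq2r_0$. This proves the first
estimate.

The distribution $D_0(\beta(r/r_0)T_{I_p})$ on $\R^4$ has total integral zero. By
(\ref{charge}), the middle term of (\ref{error}) therefore has integral
$-\pi\lambda^2\Phi(I_p)$. On its support $\chi_j=1$ if $p$ belongs to the $j$-th
cell, and $\chi_j=0$ otherwise. The last term of (\ref{error}), the cut-off in the
definition of $f'$, and the changes of trivialization contribute $o(\eps^2)$ to
the integral. Summing over the points of the $j$-th cell,
$$\langle W_y\rangle_j=\eps^2W^+_g(x_j)-\frac{\pi\lambda^2}{v_j}\sum_p\Phi(I_p)
+o(\eps^2).$$
By (\ref{count}) and Lemma 4 this equals $-\eps^2m(x_j)(y_j+O(1/n)+o(1))$, where
the constant in $O(1/n)$ does not depend on $n$. \qed

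From now on $n$ is fixed so that Lemma 5 holds.

\subsection{The linear problem}

Choose cut-off functions $\zeta_p$ and $\zeta$ such that
\begin{itemize}
\item $\zeta_p=1$ for $r_p\leq2\eps^{1/2}$, and $\zeta_p=0$ outside
$\{r_p\leq\eps^{1/4}\}$;
\item $\zeta=0$ where some $r_p\leq\eps^{3/4}$, and $\zeta=1$ where all
$r_p\geq\eps^{1/2}$.
\end{itemize}
Taking them to be functions of $\log r_p/\log\eps$ near each $p$, we can make
$\rho^i|\nabla^i\zeta_p|$ and $\rho^i|\nabla^i\zeta|$ at most $C_i/|\log\eps|$ for
$i\geq1$. Put
$$\Pi_yf=\zeta\sum_j\chi_j\langle f\rangle_j .$$

\begin{lema}
For each $\eta>0$ there is a constant $C_\eta$ such that, for all small $\eps$,
there are linear maps $R_y:C^4_{7/2}(\hat M,\V)\to C^6_{3/2}(\hat M,\Sy)$,
continuous in $y\in\cal B$, with
$$\|R_y\|\leq C_\eta,\qquad\|D_{g_y}R_y+\Pi_y-{\rm id}\|<\eta .$$
\end{lema}

\pf For fixed $\eps$, the two inequalities are convex conditions on $R_y$, and
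they persist when $y$ is moved slightly and the operator $R_y$ is kept fixed. So
continuity in $y$ can be achieved at the end by a partition of unity on $\cal B$.
We fix $y$, and let $\|f\|\leq1$.

\mn{\it Near the exceptional spheres.} By Lemma 3 there is $h_p$ on
$(X,\lambda^2g_{I_p})$ with $Dh_p=f_p$ and $\|h_p\|\leq C$. The constant does not
depend on $\lambda$, because the two weights differ by the order of $D$. By
(\ref{UV}), $g_y$ differs from $\lambda^2g_{I_p}$ by $O(\eps)$ on the support of
$\zeta_p$. These supports are disjoint, and $\zeta_pf_p=f_p$. Hence
\begin{equation}\label{inner}
\Big\|D_{g_y}\sum_p\zeta_ph_p-\sum_pf_p\Big\|=o(1).
\end{equation}

\mn{\it Away from them.} We work on $M$ with the points $p$ removed, with the
weight $\rho$ defined as before. In the chart at $x_j$ put
$$u_j=\chi_j\,(f'-\langle f\rangle_j),\qquad h_j=G*u_j .$$
Then $D_0h_j=u_j$. Split $u_j$ into one piece near each of the $n_j$ points and a
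remainder, and apply (\ref{conv}) to each piece. This gives $\|h_j\|\leq C$.

The section $u_j$ is supported in $\{r\leq3\}$, is bounded in $L^1$, and {\em has
integral zero}. So $h_j$ decays one order faster than $G$:
$$|\partial^ih_j|\leq C_i\,r^{-3-i}\qquad(r\geq4).$$
Let $K\geq4$. It follows that $D_0(\beta(r/K)h_j)-u_j$ is supported in
$\{K\leq r\leq2K\}$ and has norm at most $CK^{-5}$.

Let $h'$ be the sum over $j$ of the sections $\beta(r/K)h_j$. For small $\eps$, a
point of $M$ lies in at most $CK^4$ of their supports. On each support
$D_{g^\eps}$ differs from $D_0$ by an operator of norm at most $C_K\eps$, by
(\ref{chart}). Therefore $\|h'\|\leq C_K$, and
$$\Big\|D_{g^\eps}h'-f'+\sum_j\chi_j\langle f\rangle_j\Big\|
\leq\frac CK+C_K\,\eps,$$
where $C$ does not depend on $K$. By (\ref{UV}), $g_y$ differs from $g^\eps$ by
$O(\eps^{1/2})$ on the support of $\zeta$. Since $\zeta f'=f'$, we get, for fixed
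$K$,
\begin{equation}\label{outer}
\|D_{g_y}(\zeta h')-f'+\Pi_yf\|\leq\frac CK+o(1).
\end{equation}

Fix $K$ with $C/K<\eta/2$, and put $R_yf=\zeta h'+\sum\zeta_ph_p$. The lemma
follows from (\ref{inner}) and (\ref{outer}). \qed

\subsection{The nonlinear problem}

Write $F_{g_y}(h)=W_y+D_{g_y}h+Q_y(h)$. Since $\rho\geq\eps/C$, the norm of $h$ in
$C^6_0$ is at most $C\eps^{-3/2}\|h\|$. So (\ref{F}) gives
$$\|Q_y(h)-Q_y(\tilde h)\|\leq
C\eps^{-3/2}\,(\|h\|+\|\tilde h\|)\,\|h-\tilde h\|$$
whenever $\|h\|,\|\tilde h\|\leq\eps^{3/2}$.

Let $\eta\leq1/4$, and consider the map
$$f\longmapsto-W_y-(D_{g_y}R_y+\Pi_y-{\rm id})f-Q_y(R_yf)$$
on the ball $\|f\|\leq2C_0\eps^2$. Its Lipschitz constant is at most
$\eta+C'_\eta\,\eps^{1/2}$, which is at most $2\eta$ for small $\eps$. By Lemma 5
it is a contraction of this ball. Its fixed point $f_y$ depends continuously on
$y$, and satisfies
\begin{equation}\label{solved}
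F_{g_y}(R_yf_y)=-\Pi_yf_y,\qquad\|f_y+W_y\|\leq4\eta\,C_0\,\eps^2 .
\end{equation}

The constants in (\ref{avg}) and in Lemma 5 do not depend on $\eta$. We may
therefore fix $\eta$ so small that, for all small $\eps$,
$$\Big|y_j-\frac{\langle f_y\rangle_j}{\eps^2m(x_j)}\Big|\leq\tau
\qquad\mbox{for all $y\in\cal B$ and all }j.$$
This says that
$$y\longmapsto\Big(y_j-\frac{\langle f_y\rangle_j}{\eps^2m(x_j)}\Big)_j$$
is a continuous map of the finite-dimensional compact convex set $\cal B$ into
itself. By Brouwer's theorem it has a fixed point $y$. There all the cell averages
of $f_y$ vanish, so $\Pi_yf_y=0$. By (\ref{solved}), the metric
$\hat g=(g_y)_h$ with $h=R_yf_y$ is ASD. It is of class $C^{6,1/2}$ and is
compatible with the symplectic form $\hat\omega$ of $\hat M$.

\subsection{Smoothness}

It remains to improve $\hat g$ by a change of coordinates. Near any point, solve
the linear equation which makes $\hat g$ scalar-flat by a conformal change. A
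scalar-flat ASD metric satisfies an equation
$\Delta{\rm Ric}={\rm Rm}*{\rm Ric}$ (see [TV]), and in harmonic coordinates the
Ricci tensor is an elliptic expression in the metric [DK]. By Schauder theory the
rescaled metric is smooth in its harmonic coordinates.

The transition maps between these charts are conformal maps of class $C^7$ between
smooth metrics, so they are smooth. We thus have a smooth manifold $M'$ on which
the conformal class of $\hat g$ is smooth, and the identity $\hat M\to M'$ is a
$C^7$ diffeomorphism. On $M'$ the form $\hat\omega$ is closed and self-dual, hence
harmonic, hence smooth. Since $|\hat\omega|_{\hat g}=\sqrt2$, the metric $\hat g$
is smooth on $M'$ as well.

Approximate the identity in $C^1$ by a smooth diffeomorphism $\hat M\to M'$. The
pull-back of $\hat\omega$ is a smooth symplectic form, cohomologous to
$\hat\omega$ and uniformly close to it, and it has a smooth compatible ASD metric.
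By Moser's theorem the two forms are diffeomorphic. So $\hat\omega$ has a smooth
compatible ASD metric too.

Multiplying by $\eps^2$ restores the original scale. The argument applies to all
small $\eps$, that is, to all large $k$. \qed

\section{Examples}

Let $A_0(M,\omega)$ be the infimum of $A(g)$ over all compatible metrics. Theorem
1 applies to every $A>A_0$, and we saw in Section 2 that
$$A_0\geq\max(0,\,c_1\cdot[\omega]).$$
When equality holds, Corollary 1 shows that this threshold cannot be lowered.

\subsection{K\"ahler surfaces}

\begin{teo}
Let $(M,\omega)$ be a compact K\"ahler surface whose real first Chern class is
positive, zero or negative, and let $A>0$.
\begin{enumerate}
\item If $A<c_1\cdot[\omega]$, then no $(k,A)$-blow-up has a compatible ASD
metric.
\item If $A>c_1\cdot[\omega]$, then for all large $k$ some $(k,A)$-blow-up has
one.
\end{enumerate}
\end{teo}

\pf The first part is Corollary 1. For the second, Yau's theorem [Y] gives a
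K\"ahler metric in the class $[\omega]$ whose Ricci curvature has the sign of
$c_1$. By Moser's theorem, its pull-back $g$ by some diffeomorphism is compatible
with $\omega$. The scalar curvature does not change sign, so
$$A(g)=\frac1{4\pi}\int_M\max(s,0)=\max(0,\,c_1\cdot[\omega]).$$
Now apply Theorem 1. \qed

\mn{\bf Remark.} The proof works for any K\"ahler class containing a metric whose
scalar curvature does not change sign, for instance a metric of constant scalar
curvature.

\medskip

For $\C P^2$, with lines of area 1, the threshold is $A=3$, and the minimizers
have energy $4\pi(A-3)$. For a smooth surface of degree at least 5 in $\C P^3$,
every $A>0$ is allowed. This gives almost-K\"ahler ASD metrics on the manifolds
underlying surfaces of general type.

\subsection{The Kodaira-Thurston manifold}

Let $M$ be the product of a circle, with coordinate $t$, and a compact quotient of
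the Heisenberg group, with invariant coframe $dx,\,dy,\,\theta=dz-x\,dy$. The form
$\omega=dx\wedge dt+dy\wedge\theta$ is symplectic, and it is compatible with the
metrics
$$a^{-2}dx^2+a^2dt^2+dy^2+\theta^2\qquad(a>0)$$
(see [AD]). Their volume is constant and their curvature is $O(a^2)$. Hence
$A_0=0=c_1\cdot[\omega]$.

So for every $A>0$ and all large $k$ there is a $(k,A)$-blow-up with a compatible
ASD metric, whose least energy is $4\pi A$. These manifolds have $b_1=3$, so they
carry no K\"ahler metric.

\subsection{Fundamental groups}

Gompf [G] proved that every finitely presented group is the fundamental group of
a compact symplectic four-manifold. Blowing up does not change the fundamental
group, and so Theorem 1 has the following consequence.

\begin{cor}
Every finitely presented group is the fundamental group of a compact ASD
four-manifold with a non-integrable almost-K\"ahler structure. This structure has
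least energy among the orthogonal almost-complex structures inducing the same
orientation.
\end{cor}

Whether $A_0=\max(0,c_1\cdot[\omega])$ holds for all compact symplectic
four-manifolds is left open.

\section{References}

\mn [A] J. Armstrong, {\it Almost K\"ahler Geometry}, thesis, Oxford (1998).

\mn [AD] V. Apostolov and T. Dr\u{a}ghici, {\it The curvature and the
integrability of almost-K\"ahler manifolds: a survey}, arXiv:math/0302152.

\mn [AP] C. Arezzo and F. Pacard, {\it Blowing up and desingularizing constant
scalar curvature K\"ahler manifolds}, Acta Math. 196 (2006), 179--228.

\mn [B] C. Boyer, {\it Conformal duality and compact complex surfaces}, Math. Ann.
274 (1986), 517--526.

\mn [BHS] G. Bor, L. Hern\'andez-Lamoneda and M. Salvai, {\it Orthogonal
almost-complex structures of minimal energy}, arXiv:math/0609511.

\mn [BL] C. Bishop and C. LeBrun, {\it Anti-self-dual 4-manifolds, quasi-Fuchsian
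groups, and almost-K\"ahler geometry}, Comm. Anal. Geom. 28 (2020), 745--780.

\mn [D] S. Donaldson, {\it The approximation of instantons}, Geom. Funct. Anal. 3
(1993), 179--200.

\mn [DF] S. Donaldson and R. Friedman, {\it Connected sums of self-dual manifolds
and deformations of singular spaces}, Nonlinearity 2 (1989), 197--239.

\mn [DK] D. DeTurck and J. Kazdan, {\it Some regularity theorems in Riemannian
geometry}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981), 249--260.

\mn [G] R. Gompf, {\it A new construction of symplectic manifolds}, Ann. of Math.
142 (1995), 527--595.

\mn [I] M. Itoh, {\it The Weitzenb\"ock formula for the Bach operator}, Nagoya
Math. J. 137 (1995), 149--181.

\mn [K1] I. Kim, {\it Almost-K\"ahler anti-self-dual metrics}, Ann. Global Anal.
Geom. 49 (2016), 369--391.

\mn [K2] I. Kim, {\it Almost-K\"ahler anti-self-dual metrics on $K3\#3\CPb$},
arXiv preprint.

\mn [KLP] J. Kim, C. LeBrun and M. Pontecorvo, {\it Scalar-flat K\"ahler surfaces
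of all genera}, J. Reine Angew. Math. 486 (1997), 69--95.

\mn [MS] D. McDuff and D. Salamon, {\it Introduction to Symplectic Topology}, 3rd
ed. (Oxford Univ. Press, 2017).

\mn [S] G. Sz\'ekelyhidi, {\it An Introduction to Extremal K\"ahler Metrics}
(Amer. Math. Soc., 2014).

\mn [T] C. Taubes, {\it The existence of anti-self-dual conformal structures},
J. Differential Geom. 36 (1992), 163--253.

\mn [TV] G. Tian and J. Viaclovsky, {\it Bach-flat asymptotically locally
Euclidean metrics}, Invent. Math. 160 (2005), 357--415.

\mn [Y] S.-T. Yau, {\it On the Ricci curvature of a compact K\"ahler manifold and
the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978),
339--411.

\end{document}
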